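\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Zhat}{\widehat\ZZ}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\OO}{\mathcal O}
\newcommand{\calL}{\mathcal L}
\newcommand{\calY}{\mathcal Y}
\newcommand{\Xns}{X_{\mathrm{ns}}^+}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\defi}[1]{\textsf{#1}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
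\newtheorem{remark}[thm]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title{Counting exceptions to Serre's uniformity over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Serre's uniformity problem, in its strong form, asks whether the adelic Galois image of a non-CM elliptic curve over a number field of degree at most $d$ has index bounded in terms of $d$. We prove unconditionally that such a bound holds for all but $O_d((\log B)^4)$ of the $j$-invariants of height at most $B$. This follows from a bound for the number of non-CM points of low degree on $X_0^+(p)$ and $\Xns(p)$, in which the degree may grow like $p^{1/4}$ and $p^{1/2}$, respectively. The proof combines a form of Mumford's inequality, two identities in the Hecke algebra, and the theorems of Gross--Zagier and Kolyvagin--Logachev. We do not prove that the exceptions are finite in number.
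\end{abstract}

\maketitle

\section{Introduction}

\subsection{Serre's uniformity problem}

Consider a non-CM elliptic curve $E$ over a number field $K$. Let $G_E\subseteq \GL_2(\Zhat)$ be the image of the Galois representation on its torsion points. Serre \cite{Se} proved that $G_E$ has finite index. Call a prime $p$ \defi{exceptional} for $E/K$ if the reduction of $G_E$ modulo $p$ does not contain $\SL_2(\FF_p)$. Serre asked whether the exceptional primes are bounded in terms of $K$, and one expects a bound that depends only on $[K:\QQ]$. Over $\QQ$, the work of Serre, Mazur \cite{Ma} and Bilu--Parent \cite{BP} reduces this to the case of the normalizer of a non-split Cartan subgroup.

Zywina \cite[Theorem~1.2]{Zy} showed that, for each $K$, we have
\begin{equation}\label{E:zywina}
[\SL_2(\Zhat):G_E\cap \SL_2(\Zhat)]\leq 1382400
\end{equation}
outside a finite set of $j$-invariants, \emph{provided} that $E/K$ has no exceptional prime $p>19$. Our aim is to bound how often this proviso can fail.

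\subsection{Index bounds}

Let $h$ be the absolute logarithmic Weil height. The number of $j\in K$ with $h(j)\leq T$ grows exponentially with $T$. We show that the number of exceptions grows at most polynomially, even when $K$ varies.

\begin{thm}\label{T:degree}
For each $d\geq 1$ there is a constant $C_d$ with the following property. Let $\mathcal J_d$ be the set of $j$-invariants of the non-CM elliptic curves $E$, over number fields of degree at most $d$, that have an exceptional prime $p>C_d$ or satisfy $[\GL_2(\Zhat):G_E]>C_d$. Then for all $T\geq 2$,
\[
\#\{j\in \mathcal J_d: h(j)\leq T\}\ll_d T^4.
\]
\end{thm}

\begin{thm}\label{T:field}
Let $K$ be a number field and $T\geq 2$. For all but $O_K(T^4)$ of the $j\in K$ with $h(j)\leq T$, every non-CM elliptic curve $E/K$ with invariant $j$ has no exceptional prime $p>19$ and satisfies \eqref{E:zywina}.
\end{thm}

\subsection{Points of low degree}

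Both theorems come from a count of points on one modular curve. Throughout, the pair $(X,M)$ is one of
\[
(X_0^+(p),\,p)\qquad\text{and}\qquad (\Xns(p),\,p^2).
\]
Here $X_0^+(p)$ is the quotient of $X_0(p)$ by the Atkin--Lehner involution $w$, and $\Xns(p)$ belongs to the normalizer of a non-split Cartan subgroup. A \defi{non-CM point} is an algebraic point that is neither a cusp nor a CM point. A non-cuspidal point $P$ of $\Xns(p)$ determines one elliptic curve, and we let $h(P)$ be the height of its $j$-invariant. A non-cuspidal point of $X_0^+(p)$ determines two $p$-isogenous curves, and we take the larger of the two heights. Two points are \defi{isogenous} if their elliptic curves are.

\begin{thm}\label{T:main}
For each $b\geq 1$ there are constants $c_b, A_b>0$ such that the following holds whenever $1\leq d\leq c_bM^{1/4}$ and $T\geq 2$. Consider the non-CM points $P\in X(\Qbar)$ of degree at most $d$ with $h(P)\leq T$ that are isogenous to at most $b$ of their Galois conjugates. Their number is at most
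\[
e^{A_bd}\,M\log T.
\]
\end{thm}

The case $b=1$ covers the points with pairwise non-isogenous conjugates. For fixed $d$, taking $b=d$ covers all non-CM points of degree at most $d$.

\begin{remark}\label{R:earlier}
\hfill
\begin{enumerate}
\item
Duke \cite{Du}, Jones \cite{Jo} and Zywina \cite{Zy10} used sieves to show that almost all elliptic curves have maximal image. Their exceptional sets include the contribution of small primes, and so have exponential size in $T$.
\item
The closest earlier work is that of Dogra and Le Fourn \cite{DLF}. They use quadratic Chabauty to bound the number of \emph{rational} points of $X$ polynomially in $p$, with no restriction on the height. With isogeny estimates, this already gives a polynomial count in Theorem~\ref{T:field} for $K=\QQ$. The new content here concerns points of higher degree.
\item
Our results fall short of uniformity itself. Turcas \cite{Tu} deduces the strong form of uniformity from the Bombieri--Lang conjecture. He also reports \cite[\S1.4]{Tu} an announcement made by Alp\"oge in December 2026, with the proofs omitted, of Vojta's conjecture and of a bound $p\ll d^4$ for exceptional primes in degree $d$. That bound would supersede Theorems~\ref{T:degree} and~\ref{T:field}. It concerns degrees $d\ll p^{1/4}$, whereas Theorem~\ref{T:main} for $\Xns(p)$ extends to degrees of order $p^{1/2}$. We make no use of the announced results.
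\end{enumerate}
\end{remark}

\subsection{Notation}

Implied constants, and constants called $C$, are absolute unless we indicate otherwise. The prime $p$ is always larger than an absolute constant, and $\ell$ denotes a prime. For a place $v$ of a number field $L$, the absolute value $|\cdot|_v$ extends a standard one on $\QQ$. A sum $\sum_v$ carries the weights $[L_v:\QQ_v]/[L:\QQ]$, so we may enlarge $L$ freely.

For a point $P$ on a modular curve with Jacobian $J$, we also write $P$ for the class of $P-(\text{a cusp})$ in $J(\Qbar)\otimes\RR$. By the Manin--Drinfeld theorem, the choice of cusp is irrelevant. We write $\ip{\cdot}{\cdot}$ for the absolute N\'eron--Tate pairing and $|\cdot|$ for its norm.

\subsection{Ideas underlying the proof}

Mumford \cite{Mu} observed that distinct points of comparable height are nearly orthogonal or obtuse in the Jacobian. Parent \cite{Pa} applied this principle to quadratic points of $X_0(p)$. We prove a version with an error term of size $(\log p)/M$. It implies that at most $M$ points of comparable height have cosine larger than $C/\sqrt M$ with any given vector.

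As in the work of Kamienny and Merel on torsion, we pass from a point to the sum of its conjugates, which lies in $J(\QQ)\otimes\RR$. As in \cite{DLF}, we use the newforms with $L'(f,1)\neq 0$, each of which contributes one dimension to this space. The main task is to show that the sum has a large component in these dimensions.

For this we write the operator with eigenvalues $L'(f,1)$ as a positive combination of Hecke correspondences. A second positive combination vanishes by the functional equation. Together with Mumford's one-sided inequality, this vanishing gives the two-sided estimates that we need. We then choose a random direction, as in Rankin's method for spherical caps \cite{Ra}.

\section{Overview and proofs of the main theorems}\label{S:overview}

\subsection{Known results}\label{SS:known}

Let $J$ be the Jacobian of $X$ and put $V=J(\Qbar)\otimes\RR$. Let $f=\sum a_n(f)q^n$ run over the newforms of weight $2$ on $\Gamma_0(M)$ that are fixed by the Fricke involution. There are at most $M$ of them, and their $L$-functions have sign $-1$. We use the following facts.

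\begin{enumerate}
\item[(F1)] The Hecke operators $T_n$ with $p\nmid n$ are self-adjoint on $V$. There is a Hecke-equivariant isogeny over $\QQ$ from $J$ to the product of the abelian varieties attached to the Galois orbits of the forms $f$. For $\Xns(p)$, see \cite{Ch,dSE} and \cite[\S4]{DLF}. So $V$ is an orthogonal sum of spaces $V_f$ on which $T_n$ acts by $a_n(f)$.
\item[(F2)] We have $L'(f,1)\geq 0$. If $L'(f,1)\neq0$, then $V_f\cap (J(\QQ)\otimes\RR)$ has dimension $1$. This is due to Gross--Zagier \cite{GZ} and Kolyvagin--Logachev \cite{KL}, together with the nonvanishing and nonnegativity of twisted central values \cite{BFH,Gu}; see also the appendix of \cite{DLF}.
\item[(F3)] A non-CM point $P$ of $X$ of degree at most $d$ satisfies $\sqrt M\ll d\,(h(P)+\log 2d)$. This follows from \cite[Theorem~5.2]{LF}, a sharp form of the theorem of Masser and W\"ustholz \cite{MW}.
\item[(F4)] If two elliptic curves with invariants $j$ and $j'$ are related by an isogeny of degree $n$, then $h(j')\ll h(j)+\log 2n$; see \cite[Lemma~5]{Fa} and \cite{Si}.
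\end{enumerate}

\subsection{Two propositions}

The first proposition is proved in \S\S\ref{S:local}--\ref{S:heights}.

\begin{prop}\label{P:heights}
There is a vector $c\in V$ with $|c|^2\ll \sqrt M(\log p)^2$ such that all distinct non-CM points $P,Q$ of $X$ satisfy
\begin{enumerate}
\item $\ip PQ\leq C\,(h(P)+h(Q)+\log p)/M$,
\item $h(P)/7+\ip Pc-C\log p\leq \ip PP\leq C\,(h(P)+\log p)$.
\end{enumerate}
\end{prop}

Let $\calL$ be the positive semidefinite operator that acts on $V_f$ by $L'(f,1)/2$. The second proposition is proved in \S\ref{S:Hecke}.

\begin{prop}\label{P:Hecke}
\hfill
\begin{enumerate}
\item We have $\|\calL\|\ll\sqrt M$ and $\sum_fL'(f,1)\ll M\log p$.
\item For each $b\geq1$ there is a $c_b>0$ with the following property. Let $P$ be a non-CM point of degree $e\leq c_bM^{1/4}$ that is isogenous to at most $b$ of its conjugates. Suppose that $h(P)\leq 2T$ and $\ip PP\geq T/16$, where $T\geq M^{1/6}$. Then the sum $Z$ of the conjugates of $P$ satisfies
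\[
\ip Z{\calL Z}\gg_b e\,T\log p.
\]
\end{enumerate}
\end{prop}

\subsection{Proof of Theorem~\ref{T:main}}

By decreasing $c_b$ we may assume that $c_b\leq 1$ and that $p$ is large in terms of $b$. By (F3), the points to be counted have height at least $M^{1/6}$. After a dyadic decomposition, it suffices to show that at most $e^{O_b(d)}M$ of them satisfy $T\leq h(P)\leq 2T$, where $T\geq M^{1/6}$. Let $\mathcal P$ be the finite set of these points.

By Proposition~\ref{P:heights}, there is an absolute $C_0$ with $\ip PP\leq C_0T$ and $\ip PQ\leq C_0T/M$ for distinct $P,Q\in\mathcal P$. Put $\theta=(2C_0T/M)^{1/2}$. We claim that
\begin{equation}\label{E:cap}
\#\{P\in\mathcal P:\ip P\xi\geq\theta|\xi|\}\leq M\qquad\text{for every nonzero }\xi\in V.
\end{equation}
Indeed, if there are $k$ such points, the squared norm of their sum is at least $k^2\theta^2$ and at most $kC_0T+k^2C_0T/M$. So $k\leq M$.

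Suppose that $P\in \mathcal P$ has $\ip PP<T/16$. Proposition~\ref{P:heights}(ii) gives $\ip P{-c}\geq T/16\geq\theta|c|$. By \eqref{E:cap} there are at most $M$ such points, and we remove them from $\mathcal P$.

Let $V_1$ be the sum of the lines $V_f\cap(J(\QQ)\otimes\RR)$ with $L'(f,1)\neq0$. By (F2) and Proposition~\ref{P:Hecke}(i), the trace $t$ of $\calL$ on $V_1$ is $O(M\log p)$. Let $\gamma$ be a standard Gaussian vector in $V_1$ and put $\xi=\calL^{1/2}\gamma$.

Fix $P\in\mathcal P$, with degree $e$ and sum of conjugates $Z$. Since $\xi$ and the pairing are Galois invariant, we have $\ip P\xi=\ip u\gamma$, where $u=\calL^{1/2}Z/e\in V_1$. Proposition~\ref{P:Hecke} gives
\[
|u|^2\gg_b T(\log p)/d\qquad\text{and}\qquad \theta^2\|\calL\|\ll T/\sqrt M.
\]
In particular, $\theta\|\calL\|^{1/2}\leq|u|/2$. Write $\gamma=\gamma_1u/|u|+\gamma'$ with $\gamma'\perp u$. Then
\[
\ip P\xi-\theta|\xi|\geq \gamma_1|u|/2-\theta\,|\calL^{1/2}\gamma'|\qquad\text{if }\gamma_1\geq0.
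\]
The variables $\gamma_1$ and $\gamma'$ are independent, and $|\calL^{1/2}\gamma'|^2\leq 2t$ with probability at least $1/2$. Moreover $2\theta\sqrt{2t}/|u|\ll_b\sqrt d$. Hence $\ip P\xi>\theta|\xi|$ with probability at least $e^{-O_b(d)}$. Taking expectations in \eqref{E:cap} gives $\#\mathcal P\leq e^{O_b(d)}M$. \qed

\subsection{Proof of Theorems~\ref{T:degree} and~\ref{T:field}}

Put $b=60d$, and choose $p_0\geq 19$ so that $60d\leq c_bp_0^{1/4}$. Let $E/K$ be non-CM with $[K:\QQ]\leq d$ and $h(j_E)\leq T$. Suppose that $p>p_0$ is exceptional.

By the classification in \cite[\S2]{Se}, the image modulo $p$ lies in the normalizer of a non-split Cartan subgroup or has a reducible subgroup of index at most $60$. So $E$ gives a non-CM point $P$ of degree at most $60d$ on one of the curves $X$. By (F3) and (F4), we have $M\ll_dT^2$ and $h(P)\ll_dT$. There are $O_d(T^2/\log T)$ possible primes $p$. Each contributes $O_d(T^2\log T)$ points by Theorem~\ref{T:main}, and each point accounts for at most two $j$-invariants. This gives $O_d(T^4)$ values of $j_E$.

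It remains to bound the index when $E/K$ has no exceptional prime $p>p_0$. This deduction is known, cf.~\cite[Corollary~1.6]{Tu}. Let $m=\prod_{\ell\leq p_0}\ell$ and let $G_m$ be the image of $G_E$ in $\prod_{\ell\mid m}\GL_2(\ZZ_\ell)$. By Cadoret--Tamagawa \cite{CT}, the $\ell$-adic image has index bounded in terms of $\ell$ and $d$. The kernel of reduction modulo $m$ in $G_m$ is the product of its pro-$\ell$ projections. So $G_m$ has bounded index, and only finitely many groups $G_m$ occur.

By \cite[Lemmas~3.3, 3.5 and~3.6]{Zy}, the commutator subgroup of $G_E$ is the open subgroup $[G_m,G_m]\times\prod_{\ell\nmid m}\SL_2(\ZZ_\ell)$ of $\SL_2(\Zhat)$. Since $\det G_E$ has index at most $d$ in $\Zhat^\times$, Theorem~\ref{T:degree} follows.

For a fixed field $K$, each prime $19<p\leq p_0$ is exceptional for only finitely many $j\in K$. This follows from Faltings' theorem, as explained in \cite[\S2.7]{Zy}. Theorem~\ref{T:field} now follows from \cite[Theorem~1.2]{Zy}. \qed

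\section{Local heights}\label{S:local}

Put $N=3p$, and let $Y$ be the geometrically connected curve $X(N)$ over $\QQ(\zeta_N)$. The cover $j\colon Y\to\PP^1$ is Galois with group $G=\SL_2(\ZZ/N\ZZ)/\{\pm1\}$. Put $\mu=|G|$. The ramification indices are $e_0=3$, $e_{1728}=2$ and $e_\infty=N$. We write $h(x)=h(j(x))$, with $h(\infty)=0$.

For each place $v$ we shall define a symmetric $G$-invariant function $\lambda_v(x,y)$ of distinct points of $Y$, extended linearly to divisors. Put $\varepsilon_v=-\log|6p|_v$ for finite $v$ and $\varepsilon_v=\log p$ for infinite $v$. Thus $\sum_v\varepsilon_v\ll\log p$.

\subsection{Finite places}

Let $\calY$ be the normalization of $\PP^1_{\ZZ[\zeta_N]}$ in $Y$. We recall its structure from \cite[Chapters 10 and 13]{KM}. It is regular, and its fibres away from $N$ are smooth and connected. The cusps are disjoint sections with formal parameter $q^{1/N}$. A geometric fibre above $\ell\in\{3,p\}$ is reduced and has $\ell+1$ components. Each of them contains all of the $s_\ell=\mu/(12\ell(\ell+1))$ supersingular points.

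Let $v$ be a finite place, with completed valuation ring $\OO_v$. Since the fibres are reduced, $\calY\otimes\OO_v$ is normal. Every Weil divisor on it has a Cartier multiple \cite{MB}. If $F$ is an equation for $m$ times the closure of $y$ near the reduction of $x$, define
\[
\lambda_v(x,y)=-\tfrac1m\log|F(x)|_v\geq0.
\]
This is the usual rational intersection pairing on a normal surface.

A \defi{disc} is an $\OO_v$-morphism $\phi\colon\Spec\OO_v[[s]]\to\calY\otimes\OO_v$. For $|s_1|_v,|s_2|_v<1$ with $\phi(s_1)\neq\phi(s_2)$, we have
\begin{equation}\label{E:disc}
\lambda_v(\phi(s_1),\phi(s_2))\geq-\log|s_1-s_2|_v,
\end{equation}
because $F\circ\phi$ is divisible by $(s-s_2)^m$ when $y=\phi(s_2)$. A point with $|j|_v>1$ lies in a disc centred at a cusp, with $s=q^{1/N}$. The next lemma provides discs through the other points. Write $E(A,B)$ for the curve $y^2=x^3+Ax+B$.

\begin{lemma}\label{L:discs}
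There is an absolute integer $k\geq 1$ such that $\varpi=(6p)^k$ has the following property. Suppose that $\max(|A|_v,|B|_v)=1$ and that $E(A,B)$ has $v$-integral $j$-invariant. Consider either of the families $E(A+\varpi s,B)$ and $E(A,B+\varpi s)$. After a finite extension, any point of $Y$ given by a level structure on a fibre with $|s|_v<1$ extends along the family to a disc.
\end{lemma}

\begin{proof}
Since $j$ and $j-1728$ are integral, the discriminant of $E(A,B)$ divides a fixed power of $6$. After a finite extension, an integral change of variables gives a model with good reduction, and its $N$-torsion is rational. Apply the same change of variables to the family. If $k$ is large, we obtain an elliptic curve over $R=\OO_v[[s]]$ that is constant modulo $N^3s$.

By smoothness, an $N$-torsion point of the constant curve lifts to an $R$-point $U$. Then $NU$ lies in the formal group, with parameter in $N^3sR$. As $[N](z)=Nz+O(z^2)$, multiplication by $N$ maps $N^2sR$ onto $N^3sR$. So $U$ can be corrected to an $N$-torsion point without changing it at $s=0$. Thus all the $N$-torsion of the family is rational, and the level structure extends to a map $\Spec(R\otimes\QQ)\to Y$. This extends to $\calY$ because $R$ is normal and $j\in R$.
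\end{proof}

\subsection{Infinite places}\label{SS:infinite}

Fix a smooth rotation-invariant probability measure $\nu$ supported in $10^4\leq|j|\leq2\cdot10^4$. For infinite $v$, let $\lambda_v$ be the Green function of $Y(\CC)$ for the measure $j^*\nu/\mu$. It has a singularity $-\log|x-y|$ and mean zero in each variable.

Let $k_t(r)$ be the heat kernel of the hyperbolic plane $\HH$ at distance $r$, and put $\kappa(r)=2\pi\int_0^1k_t(r)\,dt$. The function $\kappa$ is positive and decreasing, and $\kappa(r)=-\log r+O(1)$ for $r\leq1$. For $r\geq1$, both $\kappa(r)$ and $k_1(r)$ are $O(e^{-r^2/8})$. Let $K_t(x,y)$ and $\kappa(x,y)$ be the sums of these kernels over $\Gamma(N)$. Put $L(x)=1+\log^+|j(x)|_v$.

For distinct non-cuspidal points we have
\begin{equation}\label{E:heat}
\lambda_v(x,y)=2\pi\int_0^\infty\Big(K_t(x,y)-\frac3{\pi\mu}\Big)dt+O\Big(\frac{L(x)+L(y)}\mu\Big).
\end{equation}
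To see this, let $\Delta$ be the discriminant form and put
\[
\psi(\tau)=\log\big(|\Delta(\tau)|(\operatorname{Im}\tau)^6\big)+\int\log|j(\tau)-a|\,d\nu(a).
\]
Then $\psi\ll 1+\log L$. Subtract the integral term of \eqref{E:heat} and $(\psi(x)+\psi(y))/\mu$ from $\lambda_v$. What remains is harmonic and square integrable in each variable, and hence constant. Summing over $G$ reduces to level one, and shows that the constant is $O(1/\mu)$.

Selberg's spectral gap \cite{Sel} gives, for $t\geq1$,
\begin{equation}\label{E:gap}
\Big|K_t(x,y)-\frac3{\pi\mu}\Big|\leq e^{-3(t-1)/16}\big(K_1(x,x)K_1(y,y)\big)^{1/2}.
\end{equation}
Comparison with level one shows that $K_1(x,x)\ll L(x)$.

\begin{lemma}\label{L:arch}
Let $v$ be infinite and let $x\neq y$.
\begin{enumerate}
\item If $x$ and $y$ are not cusps, then $\lambda_v(x,y)\geq\kappa(x,y)-C(\log p+L(x)+L(y))/\mu$.
\item We always have $\lambda_v(x,y)\geq-C(\log p)/\mu$.
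\end{enumerate}
\end{lemma}

\begin{proof}
In \eqref{E:heat}, use $K_t\geq0$ for $1\leq t\leq1+6\log(\mu L(x)L(y))$, and use \eqref{E:gap} for larger $t$. This gives (i). In each variable, $\lambda_v$ is superharmonic off the support of $j^*\nu$. By the minimum principle, it suffices to prove (ii) when both points lie in that support. There it follows from (i).
\end{proof}

\subsection{The global pairing}

For non-cuspidal $x$, with ramification index $e$ over the $j$-line, define
\[
\lambda_v(x,x)=\lim_{y\to x}\big(\lambda_v(x,y)+\tfrac1e\log|j(y)-j(x)|_v\big).
\]

\begin{lemma}\label{L:global}
If $x\in Y(\Qbar)$ is not a cusp and $y\in Y(\Qbar)$ is arbitrary, then
\[
\ip xy=-\sum_v\lambda_v(x,y)+\frac{h(x)+h(y)}\mu+O\Big(\frac{\log p}\mu\Big).
\]
\end{lemma}

\begin{proof}
First let $x\neq y$. The classes of $x$ and $y$ are represented by $D=x-j^*(a)/\mu$ and $D'=y-j^*(a')/\mu$. We choose $a,a'\in\QQ$ so that the supports are disjoint. By the description of the height pairing in \cite{Gr}, $-\ip xy$ equals $\sum_v\lambda_v(D,D')$ plus vertical corrections at $3$ and $p$.

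The sum $\sum_{\sigma\in G}\lambda_v(\sigma x_1,x_2)$ is the corresponding local height on $\PP^1$ of $j(x_1)$ and $j(x_2)$. Its sum over $v$ is $h(x_1)+h(x_2)+O(1)$. Therefore
\[
\sum_v\lambda_v(D,D')=\sum_v\lambda_v(x,y)-\frac{h(x)+h(y)+O(1)}\mu.
\]

Now let $v$ lie above $\ell\in\{3,p\}$, with ramification index $r$ over $\QQ(\zeta_N)$. Let $\Gamma_i$ be the components of the fibre, so $\Gamma_i\cdot \Gamma_{i'}\geq s_\ell/r$ for $i\neq i'$. Choose $\Phi=\sum a_i\Gamma_i$ with $\sum a_i=0$ and $(D+\Phi)\cdot \Gamma_i=0$ for all $i$. Since $\sum_i|D\cdot \Gamma_i|\leq2$, we have
\[
\frac{(\ell+1)s_\ell}r\sum a_i^2\leq-\Phi^2=\Phi\cdot D\leq2\Big(\sum a_i^2\Big)^{1/2}.
\]
So $-\Phi^2\leq4r/((\ell+1)s_\ell)$. The same holds for the divisor $\Phi'$ attached to $D'$. The correction at $v$ has absolute value $|\Phi\cdot\Phi'|\log\ell/(r(\ell-1))$, which is $O((\log\ell)/\mu)$ by Cauchy--Schwarz.

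For $x=y$, the same computation applies with the local symbols taken relative to a uniformizer at $x$, see \cite[\S5]{Gr}. The $e$-th power of a uniformizer agrees with $j-j(x)$ to leading order, up to a constant. That constant disappears by the product formula.
\end{proof}

\section{Proof of Proposition~\ref{P:heights}}\label{S:heights}

Let $X'$ be $X_0(p)$ if $M=p$, and $\Xns(p)$ if $M=p^2$. Over $\Qbar$ we have $X'=Y/H$ for a subgroup $H\subseteq G$ with $[G:H]\asymp M$. For a point $P$ of $X'$, we write $h(P)=h(j(P))$. If $x,y\in Y$ lie above $P,Q\in X'$, then $\ip PQ=\sum_{\sigma\in H}\ip x{\sigma y}$. Put $\lambda_v(P,Q)=\sum_{\sigma\in H}\lambda_v(x,\sigma y)$. For distinct non-cuspidal $P$ and $Q$, Lemmas~\ref{L:arch} and~\ref{L:global} give
\begin{equation}\label{E:quotient}
\ip PQ=-\sum_v\lambda_v(P,Q)+O\Big(\frac{h(P)+h(Q)+\log p}M\Big)\leq C\,\frac{h(P)+h(Q)+\log p}M.
\end{equation}

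For a point $x$ under consideration, put $\delta_v(a)=\log^+|j(x)-a|_v^{-1}$ for $a\in\{0,1728\}$, and $\delta_v(\infty)=\log^+|j(x)|_v$. If $j(x)\neq a$, then $\sum_v\delta_v(a)=h(x)+O(1)$.

\subsection{The upper bound}

\begin{lemma}\label{L:upper}
Every non-cuspidal $P\in X'(\Qbar)$ satisfies $\ip PP\ll h(P)+\log p$.
\end{lemma}

\begin{proof}
Let $x$ lie above $P$. At most three elements of $H$ fix $x$. The other elements contribute at most $C(h(P)+\log p)/M$ to $\ip PP$, by Lemmas~\ref{L:arch} and~\ref{L:global}. So it suffices to prove that $\sum_v\lambda_v(x,x)\geq-C(h(x)+\log p)$.

First suppose that $j(x)\notin\{0,1728\}$. For finite $v$, \eqref{E:disc} gives $\lambda_v(x,x)\geq\log|dj/ds|_v$ for any disc through $x$. If $|j(x)|_v>1$, the disc at a cusp has $|dj/ds|_v\geq|N|_v$. Otherwise use the family $E(A+\varpi s,B)$ of Lemma~\ref{L:discs}. From $j/(j-1728)=-4A^3/(27B^2)$ we obtain $|dj/ds|_v\geq|3\varpi j(j-1728)|_v$.

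For infinite $v$, use Lemma~\ref{L:arch}(i) and the bound $|j'(\tau)|\operatorname{Im}\tau\gg\min(1,|j|,|j-1728|)$. At every place we find that
\[
\lambda_v(x,x)\geq-\delta_v(0)-\delta_v(1728)-C(\varepsilon_v+\delta_v(\infty)),
\]
which suffices. If $j(x)\in\{0,1728\}$, the same argument with $E(\varpi s,1)$ or $E(1,\varpi s)$ gives $\lambda_v(x,x)\geq-C\varepsilon_v$.
\end{proof}

\subsection{The lower bound}

Let $R_0=\sum(1-1/e_z)z$, where $z$ runs over the elliptic points of $X'$ and $e_z\in\{2,3\}$ is the order of $z$. The curve $X_0(p)$ has at most four elliptic points and two cusps. The curve $\Xns(p)$ has $O(p)$ of each \cite{Ba}.

\begin{lemma}\label{L:lower}
Every non-CM point $P$ of $X'$ satisfies
\[
\ip PP\geq(1/6-C/p)\,h(P)+\ip P{R_0}-C\log p.
\]
\end{lemma}

\begin{proof}
Let $x$ lie above $P$. Let $R=\sum_z(|H_z|-1)z$ be the ramification divisor of $Y\to X'$, where $H_z\subseteq G_z$ denote stabilizers. Then $\deg R\ll\mu/p$ and $\ip xR=\ip P{R_0}$. We claim that for every $v$,
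\begin{equation}\label{E:ram}
\sum_{\sigma\in G-H}\lambda_v(x,\sigma x)+\lambda_v(x,R)\geq\sum_{a\in\{0,1728,\infty\}}\Big(1-\frac1{e_a}\Big)\delta_v(a)-C\varepsilon_v.
\end{equation}
We may discard any terms on the left at a total cost of $O(\varepsilon_v)$, by positivity or by Lemma~\ref{L:arch}(ii). Choose $a$ with $\delta_v(a)$ maximal. The other two values of $\delta_v$ are $O(\varepsilon_v)$, and we may assume that $\delta_v(a)$ exceeds a large absolute multiple of $\varepsilon_v$.

We shall find a point $z$ above $a$ that is close to $x$. We keep the terms $\lambda_v(x,\sigma x)$ with $\sigma\in G_z-H_z$, and the $|H_z|-1$ copies of $\lambda_v(x,z)$. This leaves $e_a-1$ terms.

\noindent$\bullet$ Suppose that $v$ is finite. There is a disc $\phi$ with $j(\phi(0))=a$ and $x=\phi(s_0)$, where
\[
-\log|s_0|_v\geq\delta_v(a)/e_a-C\varepsilon_v/e_a.
\]
For $a=\infty$ it is a disc at a cusp. For $a=0$ and $a=1728$, Lemma~\ref{L:discs} provides it from $E(\varpi s,1)$ and $E(1,\varpi s)$, respectively. Put $z=\phi(0)$. The function $j\circ\phi$ is invariant under multiplication of $s$ by $e_a$-th roots of unity, and it has ramification index $e_a$ at $0$. So $G_z$ acts on the disc by these rotations. By \eqref{E:disc}, each retained term is at least $-\log|s_0|_v$.

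\noindent$\bullet$ Suppose that $v$ is infinite and $a\neq\infty$. Then $x$ is within hyperbolic distance $O(e^{-\delta_v(a)/e_a})$ of a point $z$ above $a$. By Lemma~\ref{L:arch}(i), each retained term is at least $\delta_v(a)/e_a-C$.

\noindent$\bullet$ Suppose that $v$ is infinite and $a=\infty$. Then $x$ lies in a neighbourhood $\operatorname{Im}\tau>2$ of a cusp $z$. This is the unit disc in the coordinate $s=e^{2\pi i(\tau-2i)/N}$, and it avoids the support of $j^*\nu$. By Lemma~\ref{L:arch}(ii) and the minimum principle, $\lambda_v+C(\log p)/\mu$ dominates the Green function $\log|(1-\bar s_1s_2)/(s_1-s_2)|$ of the disc. With $n=|H_z|$ and $s=s(x)$, the retained terms therefore have sum at least
\[
-(N-1)\log|s|-\log\frac Nn+\log\frac{1-|s|^{2N}}{1-|s|^{2n}}-C\geq\Big(1-\frac1N\Big)\delta_v(\infty)-C\log p.
\]

This proves \eqref{E:ram}. Sum it over $v$ and apply Lemma~\ref{L:global}. The class of $\sum_{\sigma\in G}\sigma x$ is zero, so $-\sum_{\sigma\notin H}\ip x{\sigma x}=\ip PP$. We obtain
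\[
\ip PP-\ip P{R_0}+(2+C/p)\,h(P)\geq\big(\tfrac23+\tfrac12+1-\tfrac1N\big)h(P)-C\log p.\qedhere
\]
\end{proof}

\subsection{The Atkin--Lehner involution}

Let $X'=X_0(p)$, and let $F$ be the reduced divisor of fixed points of $w$. These points correspond to the classes of primitive quadratic forms of discriminant $-4p$ or $-p$. A reduced form with leading coefficient $a$ gives $\log^+|j|\ll\sqrt p/a$. We have $a\ll\sqrt p$, and the number of forms with a given $a$ is at most a constant times the number of divisors of $a$. Hence
\begin{equation}\label{E:fixed}
\deg F\ll\sqrt p\log p\qquad\text{and}\qquad\sum_{z\in F}h(z)\ll\sqrt p\,(\log p)^2.
\end{equation}

\begin{lemma}\label{L:w}
Every non-CM point $P$ of $X_0(p)$ satisfies
\[
\ip P{wP}\geq\ip PF-C\,(h(P)+h(wP))\,p^{-1/2}\log p-C.
\]
\end{lemma}

\begin{proof}
We compare $\lambda_v(P,wP)$ with $\lambda_v(P,F)$.

Let $v$ be finite. By the projection formula, $\lambda_v$ is the intersection pairing on the Deligne--Rapoport model over $\OO_v$ \cite{DR}. This model is smooth if $v\nmid p$. If $v\mid p$, its fibre has two components that cross at nodes and are exchanged by $w$.

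We claim that $\lambda_v(P,wP)\leq\lambda_v(P,F)$. We may assume that $w$ fixes the reduction of $P$, since otherwise the left side is zero. There is then a local function $t$ such that $t$ and $w^*t$ topologically generate the completed local ring over $\OO_v$. So the fixed scheme of $w$ is cut out by $t-w^*t$. It contains no component of the fibre, since $w$ exchanges the two cusps. Thus $t-w^*t$ is an equation for the closure of $F$. As $t-t(P)$ is regular and vanishes on $P$,
\[
\lambda_v(P,wP)\leq-\log|t(wP)-t(P)|_v=\lambda_v(P,F).
\]

Let $v$ be infinite, and let $\tau\in\HH$ represent $P$. Put $m=1+(L(P)+L(wP))/p$. We first show that $O(m)$ elements of $\Gamma_0(p)$ move $\tau$ by at most $2$. Write $\tau=g\tau_0$, with $g\in\SL_2(\ZZ)$ and $\tau_0$ in the standard fundamental domain. Apart from $O(1)$ elements, those in question are conjugate under $g$ to translations by integers $n\ll\operatorname{Im}\tau_0\ll L(P)$. If $g\notin\Gamma_0(p)$, then $p\mid n$. If $g\in\Gamma_0(p)$, then $j(wP)=j(p\tau_0)$ and so $\operatorname{Im}\tau_0\ll L(wP)/p$. This gives the bound.

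By covering with unit balls, each of $\Gamma_0(p)$ and $\Gamma_0(p)w$ has $O(me^r)$ elements that move $\tau$ by at most $r$. Now sum the kernels of \S\ref{SS:infinite} over $\Gamma_0(p)/\{\pm1\}$. We find that $K_1(wP,wP)=K_1(P,P)\ll m$. So \eqref{E:heat} and the analogue of \eqref{E:gap} for $\Gamma_0(p)$ give
\[
\lambda_v(P,wP)\leq\kappa(P,wP)+Cm.
\]

An element of $\Gamma_0(p)w$, scaled to have determinant $1$, has trace in $\sqrt p\,\ZZ$. Those of nonzero trace move $\tau$ by at least $1$, and so contribute $O(m)$ to $\kappa(P,wP)$. Those of trace zero are half-turns about distinct points $\zeta\in\HH$ above $F$. Each contributes $\kappa(2\dist(\tau,\zeta))\leq\kappa(\dist(\tau,\zeta))$. Hence $\kappa(P,wP)\leq\kappa(P,F)+Cm$, and Lemma~\ref{L:arch}(i) gives
\[
\lambda_v(P,wP)\leq\lambda_v(P,F)+Cm+\frac Cp\sum_{z\in F}\big(\log p+L(P)+L(z)\big).
\]
The lemma follows by summing over $v$ and using \eqref{E:quotient} and \eqref{E:fixed}.
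\end{proof}

\subsection{Completion of the proof}

Let $D=R_0$ if $M=p^2$, and $D=R_0+F$ if $M=p$. This divisor is effective and has bounded coefficients. Its support has $O(\sqrt M\log p)$ points, with total height $O(\sqrt M(\log p)^2)$. Apply Lemma~\ref{L:upper} to the diagonal terms of $|D|^2$ and \eqref{E:quotient} to the others. This gives $|D|^2\ll\sqrt M(\log p)^2$.

For $X=\Xns(p)$, take $c=D$. The proposition then follows from \eqref{E:quotient} and Lemmas~\ref{L:upper} and~\ref{L:lower}.

For $X=X_0^+(p)$, let $\pi\colon X_0(p)\to X$ be the quotient map and take $c=\pi_*D/2$. We have $\ip{\pi P}{\pi Q}=\ip PQ+\ip P{wQ}$. Since $D$ is $w$-invariant, we also have $\ip{\pi P}c=\ip PD$ and $|c|^2=|D|^2/2$. The upper bounds follow from \eqref{E:quotient} and Lemma~\ref{L:upper}. For the lower bound, choose the lift $P$ with $h(P)\geq h(wP)$, and add Lemmas~\ref{L:lower} and~\ref{L:w}. \qed

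\section{Proof of Proposition~\ref{P:Hecke}}\label{S:Hecke}

In this section, the integers $m$ and $n$ are positive and prime to $p$.

\subsection{Two Hecke identities}

Let $S_n$ be the correspondence on $X$ that sums the quotients by cyclic subgroups of order $n$. Then $T_n=\sum_{m^2\mid n}S_{n/m^2}$, and $\sum_{n\leq B}\deg S_n\ll B^2$.

For a non-CM point $z$, the points occurring in the divisors $S_nz$ are all distinct. They form the \defi{Hecke class} of $z$, which is a restricted product of $(\ell+1)$-regular trees over the primes $\ell\neq p$. If $y$ occurs in $S_nz$, put $n(y,z)=n$. This equals $\prod_\ell\ell^{d_\ell(y,z)}$, where $d_\ell$ is the distance in the tree at $\ell$. For points in different classes put $n(y,z)=\infty$.

Let $u=2\pi/\sqrt M$ and $W(t)=\int_t^\infty e^{-s}\,ds/s$. Each form $f$ is Fricke invariant of weight $2$, so it vanishes at $i/\sqrt M$. This fact and the usual formula for a central derivative give
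\[
\sum_{k\geq1}a_k(f)e^{-uk}=0\qquad\text{and}\qquad\sum_{k\geq1}\frac{a_k(f)}kW(uk)=\frac12L'(f,1).
\]
The terms with $p\mid k$ vanish if $M=p^2$. If $M=p$, they contribute $O(e^{-\sqrt p})$, since $|a_k(f)|\leq2k$. Define
\[
\alpha(n)=2\sqrt{u/\pi}\,\sum_me^{-um^2n},\qquad\beta(n)=\sum_m\frac{W(um^2n)}{m^2n},
\]
and put $\Theta=\sum_n\alpha(n)S_n$ and $\Lambda=\sum_n\beta(n)S_n$. By (F1), these operators on $V$ satisfy
\begin{equation}\label{E:identities}
\|\Theta\|+\|\Lambda-\calL\|\ll e^{-\sqrt p}.
\end{equation}

Comparison with a Gaussian integral gives
\begin{equation}\label{E:alpha}
\alpha(n)=n^{-1/2}+O(M^{-1/4}),\qquad n^{-1/2}e^{-un}\ll\alpha(n)\ll n^{-1/2}e^{-un/2}.
\end{equation}
Put $\omega=\log(1/u)\sum_mm^{-2}$, so that $\omega\asymp\log p$. Since $W(t)=\log^+(1/t)+O(1)$, we have $\beta(n)=\omega/n+O((\log2n)/n)$. We also have $\beta(n)\ll W(un)/n\ll \omega e^{-un}/n$. It follows that
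\begin{equation}\label{E:beta}
\beta(n)=\frac\omega n\,\mathbf 1_{n\leq M^{1/8}}+O(\alpha(n)),\qquad\sum_n\beta(n)\deg S_n\ll\sqrt M.
\end{equation}

We can now prove part (i). The eigenvalues of $S_n$ have absolute value at most $\deg S_n$, so $\|\calL\|\ll\sqrt M$. For $n>1$, the correspondence $S_n$ meets the diagonal properly. By the Lefschetz formula, the sum of its eigenvalues over the forms $f$ is then at most $\deg S_n$. Hence $\sum_fL'(f,1)\ll\beta(1)M+\sqrt M\ll M\log p$.

\subsection{A two-sided estimate}

From now on $T\geq M^{1/6}$, the prime $p$ is large in terms of $b$, and implied constants may depend on $b$. Write $\alpha(y,z)=\alpha(n(y,z))$, with $\alpha(\infty)=0$.

\begin{lemma}\label{L:mass}
Let $x$ and $z$ be non-CM points of height $O(T)$. Then
\begin{align}
\sum_{y\neq x}\max(\ip xy,0)\,\alpha(y,z)&\ll TM^{-1/4},\label{E:plus}\\
\sum_{y\neq x}|\ip xy|\,\alpha(y,z)&=\ip xx\,\alpha(x,z)+O(TM^{-1/4}).\label{E:abs}
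\end{align}
In particular, $\sum_y|\ip xy|\,\alpha(y,z)\ll T$.
\end{lemma}

\begin{proof}
By Proposition~\ref{P:heights}(i), (F4) and \eqref{E:alpha}, the first sum is
\[
\ll M^{-1}\sum_n\alpha(n)(T+\log n)\deg S_n\ll TM^{-1/4}.
\]
We have $|x|^2,|z|^2\ll T$ by Proposition~\ref{P:heights}(ii). So \eqref{E:identities} gives
\begin{equation}\label{E:zero}
\sum_y\ip xy\,\alpha(y,z)=\ip x{\Theta z}=O(Te^{-\sqrt p}).
\end{equation}
Now \eqref{E:abs} follows from the identity $|t|=-t+2\max(t,0)$.
\end{proof}

\subsection{One Hecke class}

Let $P$ be as in Proposition~\ref{P:Hecke}(ii). Let $A$ be the set of conjugates of $P$ that lie in the Hecke class of a given conjugate, and let $Z_A$ be their sum. Then $|A|\leq b$, and the Galois stabilizer of the class acts transitively on $A$.

\begin{lemma}\label{L:class}
We have $|Z_A|^2\gg T$.
\end{lemma}

\begin{proof}
Consider the matrix $K=(n(y,z)^{-1/2})_{y,z\in A}$. We first show that its eigenvalues are at least $8^{-b}$.

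The adjacency operator $\mathcal A$ of the $(\ell+1)$-regular tree has norm $2\sqrt\ell$. For $0<\rho<\ell^{-1/2}$, the kernel $\rho^{d_\ell}$ represents the operator $(1-\rho^2)(1+\ell\rho^2-\rho\mathcal A)^{-1}$, which is at least $1/8$. Let $\rho$ tend to $\ell^{-1/2}$. We obtain $K_\ell\geq E_\ell/8\geq0$ as quadratic forms on $\RR^A$, where $K_\ell=(\ell^{-d_\ell(y,z)/2})$ and $E_\ell=(\mathbf 1_{d_\ell(y,z)=0})$.

The matrix $K$ is the entrywise product of the $K_\ell$. We can choose fewer than $b$ primes that separate the points of $A$, so that the entrywise product of their matrices $E_\ell$ is the identity. The Schur product theorem now gives $K\geq8^{-b}$.

Fix $x\in A$ and let $g=(\ip xy)_{y\in A}$. By \eqref{E:alpha}, \eqref{E:zero} and \eqref{E:plus}, each $z\in A$ satisfies
\[
(Kg)_z=-\sum_{y\notin A}\ip xy\,\alpha(y,z)+O(TM^{-1/4})\geq-O(TM^{-1/4}).
\]
The Euclidean norm of $Kg$ is at least $8^{-b}\ip xx\gg T$. So the sum of its coordinates is $\gg T$. By transitivity, all the columns of $K$ have the same sum, which lies between $1$ and $b$. Hence $\ip x{Z_A}\gg T$. Now sum over $x\in A$.
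\end{proof}

\begin{lemma}\label{L:mollify}
We have $\ip{Z_A}{\calL Z_A}\gg T\log p$.
\end{lemma}

\begin{proof}
We remove the Euler factors at small primes. For a parameter $B<p$, to be chosen in terms of $b$, put
\[
D=\prod_{\ell\leq B}\frac{1+\ell^{-1}-\ell^{-1}T_\ell}{1-\ell^{-2}}.
\]
For $z\in A$, write $Dz=\sum_{z'}D(z,z')z'$ as a divisor. The number of terms, their coefficients and the numbers $n(z,z')$ are all $O_B(1)$. On the tree at $\ell$, the corresponding factor of $D$ sends the function $\ell^{-d_\ell(y,\cdot)}$ to the indicator function of $y$. Therefore
\[
\sum_{z'}\frac{D(z,z')}{n(y,z')}=
\begin{cases}1/n(y,z)&\text{if $n(y,z)$ has no prime factor $\ell\leq B$,}\\0&\text{otherwise.}\end{cases}
\]

By \eqref{E:beta}, the coefficient of $y$ in $\Lambda Dz$ is $\omega\,\mathbf 1_{n(y,z)\leq M^{1/8}}$ times this quantity, with an error $O_B(\sum_{z'}\alpha(y,z'))$. Here we have replaced the cutoff on $n(y,z')$ by the cutoff on $n(y,z)$. This only affects terms with $n\asymp_BM^{1/8}$, for which $\omega/n\ll_B\alpha(n)$.

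For $B<n\leq M^{1/8}$ we have $1/n\ll B^{-1/2}\alpha(n)$. So Lemma~\ref{L:mass} gives, for $x,z\in A$,
\[
\ip x{\Lambda Dz}=\omega\big(\ip xz+O(TB^{-1/2})\big)+O_B(T).
\]
Sum over $x$ and $z$, and take $B$ large in terms of $b$. Lemma~\ref{L:class} and \eqref{E:identities} give $\ip{Z_A}{\calL DZ_A}\gg T\log p$. Finally, $\calL$ and $D$ are scalar on each $V_f$, and $\calL\geq0$. Hence $\ip{Z_A}{\calL DZ_A}\leq\|D\|\,\ip{Z_A}{\calL Z_A}$, where $\|D\|\ll_B1$.
\end{proof}

\subsection{Completion of the proof}

The $e$ conjugates of $P$ fall into at least $e/b$ Hecke classes. Let $x$ and $z$ be conjugates in different classes. Then $\alpha(x,z)=0$. Since $\beta(n)\ll\omega\,\alpha(n)$, equations \eqref{E:identities} and \eqref{E:abs} give $|\ip x{\calL z}|\ll TM^{-1/4}\log p$. With Lemma~\ref{L:mollify}, we obtain
\[
\ip Z{\calL Z}\geq\big(c'-C'eM^{-1/4}\big)\,e\,T\log p,
\]
where $c',C'>0$ depend only on $b$. Choose $c_b\leq c'/(2C')$, and small enough that the condition $1\leq c_bM^{1/4}$ forces $p$ to be as large as we have assumed. This proves Proposition~\ref{P:Hecke}(ii). \qed

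\begin{thebibliography}{BFH90}

\bibitem[Ba10]{Ba} B.~Baran, \emph{Normalizers of non-split Cartan subgroups, modular curves, and the class number one problem}, J. Number Theory \textbf{130} (2010).

\bibitem[BP11]{BP} Y.~Bilu and P.~Parent, \emph{Serre's uniformity problem in the split Cartan case}, Ann. of Math. \textbf{173} (2011).

\bibitem[BFH90]{BFH} D.~Bump, S.~Friedberg and J.~Hoffstein, \emph{Nonvanishing theorems for $L$-functions of modular forms and their derivatives}, Invent. Math. \textbf{102} (1990).

\bibitem[CT13]{CT} A.~Cadoret and A.~Tamagawa, \emph{A uniform open image theorem for $\ell$-adic representations, II}, Duke Math. J. \textbf{162} (2013).

\bibitem[Ch98]{Ch} I.~Chen, \emph{The Jacobians of non-split Cartan modular curves}, Proc. London Math. Soc. \textbf{77} (1998).

\bibitem[DR73]{DR} P.~Deligne and M.~Rapoport, \emph{Les sch\'emas de modules de courbes elliptiques}, Lecture Notes in Math. \textbf{349}, Springer, 1973.

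\bibitem[dSE00]{dSE} B.~de Smit and B.~Edixhoven, \emph{Sur un r\'esultat d'Imin Chen}, Math. Res. Lett. \textbf{7} (2000).

\bibitem[DLF21]{DLF} N.~Dogra and S.~Le Fourn, \emph{Quadratic Chabauty for modular curves and modular forms of rank one}, Math. Ann. \textbf{380} (2021); arXiv:1906.08751.

\bibitem[Du97]{Du} W.~Duke, \emph{Elliptic curves with no exceptional primes}, C. R. Acad. Sci. Paris S\'er. I \textbf{325} (1997).

\bibitem[Fa83]{Fa} G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983).

\bibitem[Gr86]{Gr} B.~Gross, \emph{Local heights on curves}, in Arithmetic Geometry, Springer, 1986.

\bibitem[GZ86]{GZ} B.~Gross and D.~Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. \textbf{84} (1986).

\bibitem[Gu96]{Gu} J.~Guo, \emph{On the positivity of the central critical values of automorphic $L$-functions for $\GL(2)$}, Duke Math. J. \textbf{83} (1996).

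\bibitem[Jo10]{Jo} N.~Jones, \emph{Almost all elliptic curves are Serre curves}, Trans. Amer. Math. Soc. \textbf{362} (2010).

\bibitem[KM85]{KM} N.~Katz and B.~Mazur, \emph{Arithmetic moduli of elliptic curves}, Ann. of Math. Studies \textbf{108}, Princeton, 1985.

\bibitem[KL90]{KL} V.~Kolyvagin and D.~Logachev, \emph{Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties}, Leningrad Math. J. \textbf{1} (1990).

\bibitem[LF16]{LF} S.~Le Fourn, \emph{Surjectivity of Galois representations associated with quadratic $\QQ$-curves}, Math. Ann. \textbf{365} (2016); arXiv:1212.4713.

\bibitem[MW93]{MW} D.~Masser and G.~W\"ustholz, \emph{Galois properties of division fields of elliptic curves}, Bull. London Math. Soc. \textbf{25} (1993).

\bibitem[Ma78]{Ma} B.~Mazur, \emph{Rational isogenies of prime degree}, Invent. Math. \textbf{44} (1978).

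\bibitem[MB89]{MB} L.~Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem, I}, Ann. Sci. \'Ecole Norm. Sup. \textbf{22} (1989).

\bibitem[Mu65]{Mu} D.~Mumford, \emph{A remark on Mordell's conjecture}, Amer. J. Math. \textbf{87} (1965).

\bibitem[Pa18]{Pa} P.~Parent, \emph{Heights on squares of modular curves}, Algebra Number Theory \textbf{12} (2018).

\bibitem[Ra55]{Ra} R.~Rankin, \emph{The closest packing of spherical caps in $n$ dimensions}, Proc. Glasgow Math. Assoc. \textbf{2} (1955).

\bibitem[Sel65]{Sel} A.~Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math. \textbf{8} (1965).

\bibitem[Se72]{Se} J.-P.~Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. \textbf{15} (1972).

\bibitem[Si86]{Si} J.~Silverman, \emph{Heights and elliptic curves}, in Arithmetic Geometry, Springer, 1986.

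\bibitem[Tu26]{Tu} G.~C.~Turcas, \emph{On Serre's uniformity question and the Bombieri--Lang conjecture}, arXiv:2612.13015.

\bibitem[Zy10]{Zy10} D.~Zywina, \emph{Elliptic curves with maximal Galois action on their torsion points}, Bull. London Math. Soc. \textbf{42} (2010).

\bibitem[Zy24]{Zy} D.~Zywina, \emph{Open image computations for elliptic curves over number fields}, arXiv:2403.16147.

\end{thebibliography}

\end{document}
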